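\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\eq}{\mathrm{eq}}

\title{No efficient approximation scheme for scheduling jobs\\ with precedence constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider makespan minimization for $n$ unit size jobs with precedence constraints on $m$ identical machines. For constant $m$ there are several approximation schemes and, since very recently, exact polynomial time algorithms. In all of them the exponent of $n$ grows with $m$. For exact algorithms this is explained by W[2]-hardness, but that result leaves room for an approximation scheme with a running time such as $2^{\poly(m/\eps)}n^{O(1)}$.

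We show that the dependence on $m$ persists even for the approximation ratio $1.001$. We reduce the satisfiability of a circuit with $\nu$ inputs and depth $D$ to a gap instance with $m$ machines and $2^{O(\nu/m)+\poly(m,D)}$ jobs. If satisfiability of shallow circuits needs time $2^{\Omega(\nu)}$, then a $1.001$-approximation needs time $n^{\Omega(m)}$ for every large fixed $m$. In that case no approximation scheme runs in time $f(m,\eps)n^{g(\eps)}$, and a PTAS exists exactly when the number of machines is bounded. If 3SAT needs time $2^{\nu^{1-o(1)}}$, then the ratio $1.001$ cannot be reached in time $2^{\poly(m)}n^{m^{1-\eps}}$, nor in polynomial time on $(\log n)^{\eps}$ machines. The bounds also hold with preemption. They hold for a class of precedence orders that can be solved exactly in time $n^{O(m)}$, so on this class the exponent is tight up to a constant factor.
\end{abstract}

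\section{Introduction}

Scheduling under precedence constraints is among the oldest problems in approximation algorithms. In its unit size version, written $P|prec,p_j=1|C_{\max}$, we are given $n$ jobs of length one, a partial order on them, and $m$ identical machines. A job may start only after all its predecessors have ended, and the last job should end as early as possible. Graham's List Scheduling achieves the ratio $2-\frac1m$~\cite{Graham}. If $m$ is part of the input, then every ratio below $4/3$ is NP-hard~\cite{LRK}, and every constant ratio below $2$ is hard under a variant of the Unique Games Conjecture~\cite{Svensson}.

Much of the later work therefore concerns small $m$. Levey and Rothvoss~\cite{LR} used an LP hierarchy to obtain a $(1+\eps)$-approximation for constant $m$, and Garg~\cite{Garg} made the running time quasi-polynomial. Li~\cite{Li} replaced the hierarchy by guessing and reached the time $n^{O((m^4/\eps^3)\log^3\log n)}$. Das and Wiese~\cite{DW} gave a simple QPTAS that guesses the positions of a few jobs and recurses. In 2026 the case of constant $m$ was solved exactly: a manuscript by OpenAI~\cite{OpenAI} gives a polynomial time algorithm for $m=3$, and Jansen~\cite{Jansen} gives one with running time $m^{O(m^2)}n^{O(m^2)}$ for every $m\ge3$.

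What an approximation scheme could still offer is an exponent that does not depend on $m$. Known lower bounds do not exclude this. Bodlaender and Fellows~\cite{BF} proved that the exact problem is W[2]-hard with parameter $m$, but their reduction only separates a large makespan $T$ from $T+1$. The reductions with a constant gap~\cite{LRK,Svensson} produce instances in which $n$ is polynomial in $m$, and these can be solved by brute force in time $2^{\poly(m)}$. So it was conceivable that a small error lets one replace $n^{\poly(m)}$ by $f(m,\eps)n^{O(1)}$, perhaps even with $f(m,\eps)=2^{\poly(m/\eps)}$.

\subsection{Our Contribution}

We rule out such schemes under hypotheses on satisfiability. Our main result is an unconditional reduction (Theorem~\ref{thm:reduction}). For any sufficiently large $m$, it turns a circuit with $\nu$ inputs and depth $D$ into an instance with $m$ machines and $2^{O(\nu/m)+\poly(m,D)}$ jobs, such that a $1.001$-approximation decides whether the circuit is satisfiable.

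We do not use the Exponential Time Hypothesis, which has recently been reported to be false (see~\cite{MIT}). Instead we use either of the following two assumptions. Circuits have one output and fan-in two.

\begin{description}
\item[Hypothesis A.] There is a $\delta>0$ such that for no $\gamma>0$ the satisfiability of circuits with $\nu$ inputs and depth at most $\nu^{\gamma}$ can be decided in time $O(2^{\delta\nu})$.
\item[Hypothesis B.] For no $\eps>0$ can 3SAT on $\nu$ variables be decided in time $O(2^{\nu^{1-\eps}})$.
\end{description}

Hypothesis~A is a much weakened form of the assumption of Abboud, Hansen, Vassilevska Williams and Williams~\cite{AHWW} that brute force is essentially optimal for circuits of polylogarithmic depth. If it fails, then every function in NC can be inverted on $\nu$-bit inputs in time $O(2^{\delta\nu})$, for every $\delta>0$. We know of no way to refute it using a fast algorithm for 3SAT, since the translation of a circuit into a 3-CNF costs one variable per gate. Hypothesis~B is a form of the satisfiability hypothesis of Stearns and Hunt~\cite{SH}; see also~\cite{MIT}.

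Under Hypothesis~A, a $1.001$-approximation needs time $n^{\Omega(m)}$ for every large fixed $m$. This excludes the running time $f(m,\eps)n^{g(\eps)}$ for all functions $f$ and $g$. Together with Jansen's algorithm it also gives a dichotomy. If the number of machines is bounded, the problem is in P. If it may grow with $n$, however slowly, there is no PTAS. Under Hypothesis~B we exclude the running time $2^{\poly(m)}n^{m^{1-\eps}}$, and a PTAS for $m\le(\log n)^{\eps}$. The precise statements are in Theorem~\ref{thm:main}.

Our instances have a simple shape. A \emph{track} is a sequence of \emph{levels}, where a level is a set of jobs that precede all jobs in the later levels of the track. The \emph{width} of a level is its number of jobs. We use fewer than $m$ tracks and no constraints between different tracks. Thus the instances are level orders in the sense of Dolev and Warmuth~\cite{DolevW}. A dynamic program that records the number of finished jobs in each track solves them exactly in time $n^{O(m)}$. Under Hypothesis~A, approximation therefore saves at most a constant factor in the exponent on this class.

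The idea of the reduction is as follows. All tracks have $T$ levels. A schedule of length close to $T$ must advance every track almost all the time, so its main freedom is to shift the tracks against each other. As in~\cite{BF}, we store data in these shifts. Two difficulties arise in the approximate setting. A short conflict costs almost nothing, so wrong data must be penalized during a constant fraction of the schedule. Also, no single track can see the data, because it runs through all its levels whatever its shift is.

We read the index of a level as a list of digits that encodes a run of an interactive proof. Differences between the leading digits of the tracks store an assignment. The following digits alternate between messages of the prover, again stored as differences, and coins of the verifier, on which the tracks have to agree. The schedule plays the role of the prover. The widths of the levels follow square waves that nearly cancel if the verifier accepts. To obtain a gap independent of $m$, we let $\Theta(m)$ \emph{light} tracks perform different tests simultaneously against the same two \emph{heavy} tracks.

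Several ingredients are borrowed. The interactive proof combines the sum-check protocol~\cite{LFKN} with the layer-by-layer verification of~\cite{GKR}, and we analyze it round by round as in~\cite{CCH}. Protocols with distributed inputs were used in~\cite{AW}, and for hardness of approximation in~\cite{ARW,KLM,CGLRR}. Spreading a witness over many parties by a code resembles~\cite{Ligero}, and we multiply shared values as in~\cite{BGW}. We also use bit sampling~\cite{IM}, and widely separated frequencies as known from shop scheduling~\cite{FS,MS} and deletion codes~\cite{BGH}. Our contribution is the realization of such a proof by shifts of tracks, with a constant gap and only $O(\nu/m)$ bits for the assignment per track.

We do not obtain our result from the assumption $\mathrm{FPT}\ne\mathrm{W}[1]$, and we leave this open. We have also not optimized the constant $1.001$.

\section{Reduction}

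Throughout, $m$ is larger than a suitable absolute constant, and all constants hidden in $O(\cdot)$ and $\poly(\cdot)$ are absolute. Fix an even integer $k$ with
\begin{equation}\label{eq:k}
k/4000\le m-5k\le k/2000 .
\end{equation}
There will be two heavy tracks $A,B$ and $k$ light tracks $1,\dots,k$. We write $[k]=\{1,\dots,k\}$.

The input is a circuit with $\nu\ge2$ inputs and depth at most $D$, where $D\ge\log_2\nu$. After unfolding it and increasing $D$ by a constant factor, we may assume that it is a complete binary tree of NAND gates of depth $D$, whose leaves are literals or constants.

\paragraph{Addresses.}
Let $k'=\lfloor k/6\rfloor$ and $d=\lceil\nu/k'\rceil$. After adding dummy inputs, we view an assignment as a matrix $y=(y_{ej})$ with rows $e\in[k']$ and columns $y_0,\dots,y_{d-1}\in\F_2^{k'}$.

Fix a linear map $\Enc\colon\F_2^{k'}\to\F_2^k$ under which every nonzero vector gets more than $k/4$ ones. It exists because a random linear map fails on a given nonzero vector with probability less than $2^{-k/6}$. Call $S\subseteq[k]$ \emph{large} if $|S|\ge3k/4$. For large $S$, the restriction of $\Enc$ to the coordinates in $S$ is injective, so it has a linear left inverse $\Dec_S$. We also apply the matrices $\Enc$ and $\Dec_S$ to vectors over extension fields of $\F_2$.

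An \emph{address} is a nonnegative integer $x$. For $0\le j<d$ we write its $j$-th digit in base four as $2\,\hi_j(x)+\lo_j(x)$ with $\hi_j(x),\lo_j(x)\in\{0,1\}$. Given addresses $x_A,x_1,\dots,x_k$, define over $\F_2$
\begin{equation}\label{eq:sigma}
\sigma_{ij}=\hi_j(x_i)+\hi_j(x_A)+\lo_j(x_A)\bigl(1+\lo_j(x_i)\bigr).
\end{equation}
The intention is that $\sigma_{ij}=\Enc(y_j)_i$ for a satisfying assignment $y$.

\paragraph{The protocol.}
Let $\F$ be a field of characteristic two whose size $q$ is fixed below. In each round the prover sends a message, and then the verifier sends a \emph{coin} from $\F$.

We recall the sum-check protocol. It starts with a claimed value for $\sum_{u\in\{0,1\}^t}P(u)$, where $P$ has degree at most three in each variable. In its $h$-th round the prover sends a univariate polynomial $f$ of degree at most three, supposedly $\sum_{u\in\{0,1\}^{t-h}}P(r_1,\dots,r_{h-1},\cdot,u)$. The verifier checks that $f(0)+f(1)$ is the currently claimed value and sends a coin $r_h$. The new claimed value is $f(r_h)$. After $t$ rounds the claim concerns $P(r_1,\dots,r_t)$.

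For an assignment $y$, let $G_t\colon\F^t\to\F$ be the multilinear extension of the values of the nodes at depth $t$ of the tree, indexed by $\{0,1\}^t$. Let $\eq(z,u)=\prod_h(1+z_h+u_h)$, the multilinear extension of equality. The protocol starts with the claim $G_0=1$ and has three stages.

\begin{enumerate}
\item For $t=0,\dots,D-1$, we have a claim about $G_t(z)$, where $z$ consists of earlier coins. We run sum-check on the identity
\[
G_t(z)=\sum_{u\in\{0,1\}^t}\eq(z,u)\bigl(1+G_{t+1}(u,0)\,G_{t+1}(u,1)\bigr).
\]
It ends at a point $z'$ with a claimed value $v$. The prover sends a polynomial $f$ of degree at most one, supposedly $G_{t+1}(z',\cdot)$. The verifier checks that $v=\eq(z,z')(1+f(0)f(1))$ and sends a coin $\rho$. The new claim is $G_{t+1}(z',\rho)=f(\rho)$.

\item Now the claim has the form $G_D(z)=v$. Since leaves are literals or constants, we have $G_D(z)=\alpha_0+\sum_{e,j}\alpha_{ej}y_{ej}$, with coefficients that depend only on $z$ and the circuit. For each $e\in[k']$ the prover sends a vector $\mu_e\in\F^{k'}$, supposedly $\sum_j\alpha_{ej}y_j$. The verifier checks that $v=\alpha_0+\sum_e(\mu_e)_e$. The new claims are
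\begin{equation}\label{eq:claims}
\sum_j\alpha_{ej}\sigma_{ij}=\Enc(\mu_e)_i\qquad(e\in[k'],\ i\in[k]).
\end{equation}

\item Identify the indices $j$ with points of $\{0,1\}^\ell$, where $\ell=\lceil\log_2 d\rceil$. Pad the sequences $(\alpha_{ej})_j$, $(\hi_j(x))_j$ and $(\lo_j(x))_j$ with zeros and extend them multilinearly. By~\eqref{eq:sigma}, each left side in~\eqref{eq:claims} is then a sum over $\{0,1\}^\ell$ of a polynomial of degree at most three in each variable. We run all these sum-checks in parallel with common coins, ending at a point $z^*$. For each $c\in\{A\}\cup[k]$ the prover sends a pair $\psi_c\in\F^2$, supposedly the values at $z^*$ of the extensions of $\hi(x_c)$ and $\lo(x_c)$. The verifier checks the final claim for $(e,i)$ by substituting $\psi_A$ and $\psi_i$.
\end{enumerate}

We add dummy coins and pad the messages, so that there are $R=O(D^2)$ rounds, each with a message $g_h$ of the same number $O(k^2)$ of field elements and one coin $r_h$. Let $q$ be the least power of two with
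\begin{equation}\label{eq:q}
q\ge3\cdot2^k\,k(k+2)R .
\end{equation}

A \emph{transcript} is a pair $(g,r)$ with $g=(g_1,\dots,g_R)$ and $r=(r_1,\dots,r_R)$. It is \emph{valid} if all checks pass. There are $O(k^2R)$ checks. Each is an equation of degree at most two in $g$, whose coefficients depend only on $r$ and the circuit. A transcript is \emph{truthful for $c$} if $\psi_c$ has its supposed value. This is the only condition that involves an address.

\paragraph{Tests and labels.}
A \emph{record} $(x,g,r)$ consists of an address and a transcript. Suppose that each track $c$ has a record $(x_c,g^c,r^c)$. Put $g=g^A+g^B$ and fix $\omega\in\F\setminus\F_2$. We say that the light track $i$ \emph{passes} if
\begin{enumerate}
\item[(T1)] $r^A=r^B=r^i$,
\item[(T2)] $g^i=g^A+\omega g$,
\item[(T3)] the transcript $(g,r^A)$ is valid, and
\item[(T4)] the transcript $(g,r^A)$ is truthful for $A$ and for $i$.
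\end{enumerate}

We express these conditions by \emph{additive} equations. Such an equation says that three terms sum to zero, where the terms are computed from the records of $A$, $B$ and $i$, respectively. Conditions (T1) and (T2) already have this form. Given (T1), every track can use its own coins in place of $r^A$. Then (T4) is additive, since $\psi_A$ and $\psi_i$ are parts of $g^A+g^B$, and their supposed values are computed from the records of $A$ and of $i$.

For (T3), the constant and linear parts of a check are clearly sums of such terms. Let $E$ be its homogeneous quadratic part. We have $E(g^A+\xi g)=E(g^A)+\xi\beta+\xi^2E(g)$ for all $\xi\in\F$ and some $\beta$ independent of $\xi$. Taking $\xi=1$ and $\xi=\omega$ and using (T2) gives
\[
(\omega^2+\omega)E(g)=(1+\omega)E(g^A)+\omega E(g^B)+E(g^i),
\]
where $\omega^2+\omega\ne0$. So (T3) is additive as well, given (T1) and (T2).

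Let $M=O(k^2R)$ be the number of resulting equations and let $Z=\F^M$. Collecting the terms, we obtain \emph{labels} $\lambda_A,\lambda_B\in Z^k$ and $\lambda_1,\dots,\lambda_k\in Z$. Each depends only on the record of its own track, and
\begin{equation}\label{eq:labels}
i\text{ passes}\iff(\lambda_A)_i+(\lambda_B)_i+\lambda_i=0 .
\end{equation}

\paragraph{Registers and positions.}
For $j\in[k]$ let
\[
W_j=\{(u,v)\in Z^k\times Z^k: u_j=v_j\},\qquad W=W_1\times\dots\times W_k .
\]
We call the components $w^j=(u^j,v^j)$ of an element $w\in W$ its \emph{registers}, and we put $\Sigma_A(w)=\sum_ju^j$ and $\Sigma_B(w)=\sum_jv^j$. By choosing bases over $\F_2$, we identify messages and elements of $W$ with bit strings. Let $\Gamma$ be the total number of bits in $R$ messages and one element of $W$, and let $K=k^2(\Gamma+1)$.

A \emph{position} is a tuple
\[
p=(x,\ \tau_1,r_1,\ \dots,\ \tau_R,r_R,\ \tau_*).
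\]
Here $0\le x<K4^d$ and $r_h\in\F$, while $\tau_1,\dots,\tau_R,\tau_*$ are strings of \emph{digits} from $\{0,\dots,K-1\}$. The string $\tau_h$ has one digit per bit of a message, and $\tau_*$ has one digit per bit of an element of $W$. The position determines a record $(x,g,r)$ with $g_h=\tau_h\bmod2$, and an element $w=\tau_*\bmod2$ of $W$. We order the $N=4^dK^{\Gamma+1}q^R$ positions lexicographically, using any fixed order on $\F$.

\paragraph{States.}
There are two \emph{channels}, named $A$ and $B$. A heavy track uses only the channel with its own name, and a light track uses both. At each position, a track $c$ has a \emph{state} $Y_{c,H}$ in each channel $H$ that it uses. A state consists of a \emph{key} and $k$ \emph{coordinates}. The $j$-th coordinate is $(w^j,1)$ if $c=j$, and $(w^j,0)$ otherwise. The keys are as follows, where $\iota_i\colon Z\to Z^k$ places its argument in component $i$ and zeros elsewhere.
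\[
\begin{array}{l|ll}
 & \text{channel }A & \text{channel }B\\\hline
\text{heavy track} & (A,\ \Sigma_A(w)+\lambda_A) & (B,\ \Sigma_B(w)+\lambda_B)\\
\text{light track }i & (A,\ \Sigma_A(w)) & (B,\ \Sigma_B(w)+\iota_i(\lambda_i))
\end{array}
\]
The \emph{similarity} $\kappa(Y,Y')$ of two states is $0$ if their keys differ. Otherwise it is $2^{-\Delta}$, where $\Delta$ is the number of coordinates in which they differ.

\paragraph{Waves.}
For a state $Y$ and a set $J\subseteq[k]$, the \emph{letter} of $(Y,J)$ consists of $J$, the key of $Y$, and the coordinates of $Y$ outside $J$. Thus $\kappa(Y,Y')$ is the fraction of sets $J$ for which $Y$ and $Y'$ have the same letter.

We encode letters injectively by $\Lambda=\poly(k,D)$ bits and choose a prime $Q$ with $k\Lambda\le Q\le2k\Lambda$. The bits of a letter are the coefficients of a polynomial over $\F_Q$. The polynomials of two distinct letters agree in fewer than $\Lambda\le Q/k$ points. We call the elements of $\F_Q^2$ \emph{symbols} and number them from $1$ to $Q^2$.

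The \emph{wave} of $Y$ is the following string of signs $\pm1$.
\begin{itemize}
\item The wave consists of $k$ identical \emph{periods}.
\item A period has one \emph{block} for each $J\subseteq[k]$, in a fixed order. The block carries the letter of $(Y,J)$. Let $f$ be the polynomial of this letter.
\item A block has one \emph{cell} for each $\theta\in\F_Q$, in a fixed order. The cell carries the symbol $(\theta,f(\theta))$.
\item A cell has length $L_0=k^{Q^2+1}$. If its symbol has number $z$, it consists of alternating \emph{runs} of $+1$ and $-1$ of length $k^z$, starting with $+1$.
\end{itemize}
A wave has length $L=k2^kQL_0$. Since $k$ is even, every cell sums to zero.

\paragraph{Jobs.}
For each track and each channel it uses, we concatenate the waves of its states at all $N$ positions. This gives a \emph{signal} of length $T=NL$. We denote the signals of $A$ and $B$ by $a$ and $b$, and the signals of the light track $i$ in channels $A$ and $B$ by $a_i$ and $b_i$. Every track has $T$ levels. The widths of the levels are given by the corresponding signs as
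\[
k-\tfrac k2\,a\ \text{ for }A,\qquad k-\tfrac k2\,b\ \text{ for }B,\qquad 3+a_i+b_i\ \text{ for }i .
\]
This completes the instance. If we select one level from each track, their total width is $5k+X$, where
\begin{equation}\label{eq:X}
X=\sum_{i=1}^k(a_i+b_i)-\frac k2(a+b).
\end{equation}
The maximum widths of all tracks sum to at most $8k\le2m$, and each single width lies between $1$ and $m$.

\section{Analysis}

We first bound the size of the instance.

\begin{lemma}\label{lem:size}
There is an absolute constant $c_0\ge1$ such that $2^{\nu/m}\le n\le\bar n:=2^{61\nu/m+(mD)^{c_0}}$ and the instance can be constructed in time $\bar n^{c_0}$.
\end{lemma}

\begin{proof}
Waves sum to zero, so $n=5kT$. The numbers $R,\log q,M,\Gamma,K$ and $Q$ are bounded by $\poly(k,D)$. Hence $4^d\le n\le4^d2^{\poly(k,D)}$. By~\eqref{eq:k}, we have $\nu/m\le2d\le61\nu/m+2$ for large $m$. The code and the field can be found by exhaustive search in time $2^{\poly(k,D)}$, and the width of any given level can be computed within the same bound.
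\end{proof}

It remains to show that the optimal makespan is at most $1.0001\,T$ if the circuit is satisfiable, and more than $1.00125\,T$ otherwise.

\subsection{Lucky coins}

We start with the two properties of the protocol that we need.

\begin{lemma}\label{lem:honest}
If the circuit is satisfiable, there are offsets $0\le o_1,\dots,o_k<4^d$ with the following property. For any address $x_A$ and the addresses $x_i=x_A+o_i$, the prover can choose each $g_h$ as a function of $r_1,\dots,r_{h-1}$ so that the transcript is always valid and truthful for all $c\in\{A\}\cup[k]$.
\end{lemma}

\begin{proof}
Let $y$ be a satisfying assignment and put $o_i=\sum_j2\,\Enc(y_j)_i\,4^j$. The $j$-th digit of $x_i$ is congruent modulo four to the $j$-th digit of $x_A$, plus $2\,\Enc(y_j)_i$, plus a carry in $\{0,1\}$. The carry flips the high bit exactly when $\lo_j(x_A)=1$ and $\lo_j(x_i)=0$. So~\eqref{eq:sigma} gives $\sigma_{ij}=\Enc(y_j)_i$. If the prover sends the supposed messages for $y$, then all claims are true and all checks pass.
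\end{proof}

\begin{lemma}\label{lem:lucky}
Suppose that the circuit is unsatisfiable. For any addresses $x_A,x_1,\dots,x_k$ and any partial transcript $(g_1,r_1,\dots,r_{h-1},g_h)$, we can call at most $3\cdot2^k$ values of $r_h$ \emph{lucky}, such that the following holds. Every valid transcript that is truthful for $A$ and for all members of some large set contains a lucky coin.
\end{lemma}

\begin{proof}
For each large $S$, let $y^S$ be the assignment with columns $y^S_j=\Dec_S((\sigma_{ij})_{i\in S})$. Call $r_h$ lucky if some polynomial sent in round $h$ differs from the supposed polynomial but agrees with it at $r_h$. In Stage~1 we compare with the supposed polynomial for each of the assignments $y^S$, which gives at most $3\cdot2^k$ values. In Stage~3 the supposed polynomials are determined by the addresses and the earlier coins, which gives at most $3k^2\le3\cdot2^k$ values. Dummy coins are never lucky.

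Consider a valid transcript without lucky coins that is truthful for $A$ and for all members of a large set $S$. In any round in which polynomials are sent, a false claim leads to a false claim. Indeed, the check forces the polynomial sent to differ from the supposed one, and then the two also differ at the coin.

The initial claim $G_0=1$ is false for $y^S$. So the claim entering Stage~2 is false for $y^S$, and the check there implies $\mu_e\ne\sum_j\alpha_{ej}y^S_j$ for some $e$. If~\eqref{eq:claims} held for this $e$ and all $i\in S$, then applying $\Dec_S$ would give $\mu_e=\sum_j\alpha_{ej}y^S_j$. Hence~\eqref{eq:claims} is false for some $i\in S$, and this claim stays false throughout Stage~3. But $\psi_A$ and $\psi_i$ are correct, so the final check fails. This is a contradiction.
\end{proof}

\subsection{Linked tracks}

A \emph{configuration} assigns a position $p_c$ to each of the $k+2$ tracks $c$. In a configuration, the states $Y_{i,H}$ and $Y_{H,H}$ always differ in coordinate $i$. Their similarity is therefore either $1/2$ or at most $1/4$. We call the light track $i$ \emph{linked} if
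\[
\kappa(Y_{i,A},Y_{A,A})=\kappa(Y_{i,B},Y_{B,B})=1/2 .
\]

\begin{lemma}\label{lem:link}
If at least two light tracks are linked in a configuration, then every linked track passes.
\end{lemma}

\begin{proof}
Let $w_c\in W$ be the element determined by $p_c$. If $i$ is linked, then $w_A$, $w_B$ and $w_i$ agree in all registers other than $i$. Using two different linked tracks, we conclude that $w_A=w_B$.

Now let $i$ be linked, and let $(u,v)\in W_i$ be the $i$-th register of $w_i+w_A=w_i+w_B$. All its other registers are zero. Equality of the keys gives $u=\lambda_A$ in channel $A$ and $v=\lambda_B+\iota_i(\lambda_i)$ in channel $B$. Since $u_i=v_i$, the track passes by~\eqref{eq:labels}.
\end{proof}

\begin{lemma}\label{lem:align}
If the circuit is satisfiable, there is a sequence of at least $(1-1/k^2)N$ configurations in which every $p_c$ is strictly increasing and all light tracks are always linked.
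\end{lemma}

\begin{proof}
Call a position $p$ \emph{regular} if its address is less than $(K-1)4^d$ and all its $\Gamma$ digits are at most $K-2$. The fraction of regular positions is $(1-1/K)^{\Gamma+1}\ge1-1/k^2$.

For a regular $p$, let $g_1,\dots,g_R$ be the messages of the prover from Lemma~\ref{lem:honest} for the address and the coins of $p$. We define a configuration as follows.
\begin{itemize}
\item Let $p_A=p$.
\item Obtain $p_B$ from $p$ by adding the bits of $g_h$ to the digits of $\tau_h$, for every $h$.
\item Obtain $p_i$ from $p$ by adding $o_i$ to the address and the bits of $\omega g_h$ to the digits of $\tau_h$, for every $h$.
\end{itemize}
By Lemma~\ref{lem:honest} all light tracks pass. Hence $(\lambda_A,\lambda_B+\iota_i(\lambda_i))\in W_i$ by~\eqref{eq:labels}. We finally add to the string $\tau_*$ of $p_i$ the bits of the element of $W$ that has this pair in register $i$ and zeros elsewhere. This does not change any label, and it makes $i$ linked.

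As $p$ is regular, none of these additions leaves the allowed range. The amount added to a component of $p$ depends only on earlier components. So if two regular positions first differ in some component, the same amounts are added to both up to and including that component. Hence every map $p\mapsto p_c$ is strictly increasing.
\end{proof}

\begin{lemma}\label{lem:few}
Suppose that the circuit is unsatisfiable. Consider any sequence of configurations in which every $p_c$ is nondecreasing. Among its configurations with at least $3k/4$ linked tracks, $p_A$ takes at most $N/k$ different values.
\end{lemma}

\begin{proof}
In such a configuration all linked tracks pass, by Lemma~\ref{lem:link}. By Lemma~\ref{lem:lucky}, some coin $r_h^A$ of the transcript $(g^A+g^B,r^A)$ is lucky.

Fix $h$ and truncate all positions just before $r_h$. Let $N_h$ be the number of possible truncated positions. Each of the $k+2$ truncated positions is nondecreasing along the sequence, so at most $(k+2)N_h$ different tuples of them occur. Such a tuple determines all addresses and the partial transcript up to the $h$-th message, and hence the set of lucky values of $r_h$. It therefore accounts for at most $(3\cdot2^k/q)(N/N_h)$ values of $p_A$ whose $h$-th coin is lucky. Summing over all tuples and all $h$ gives at most $3\cdot2^k(k+2)RN/q$ values. By~\eqref{eq:q} this is at most $N/k$.
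\end{proof}

\subsection{Correlation of waves}

We now relate similarities to products of signs. For two waves that are read in lockstep, the relation is almost an equality.

\begin{lemma}\label{lem:inner}
The inner product of the waves of $Y$ and $Y'$, divided by $L$, lies between $\kappa(Y,Y')$ and $\kappa(Y,Y')+1/k$.
\end{lemma}

\begin{proof}
Two cells with the same symbol are equal. Two cells with different symbols are orthogonal, because each longer run covers an even number of shorter runs. So the quantity in question is the fraction of cells in which the two symbols agree. The letters agree in a $\kappa(Y,Y')$-fraction of the blocks. In any other block the symbols agree in at most a $1/k$-fraction of the cells.
\end{proof}

A schedule can shift and stall the tracks, so we need a bound that allows for this. A \emph{traversal with $s$ repeats} of a signal is a nondecreasing surjection $[T+s]\to[T]$. It specifies the index visited at each \emph{step} $t\in[T+s]$. A step is \emph{fresh} if it is the first visit to its index. Exactly $s$ steps are not fresh.

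\begin{lemma}\label{lem:stall}
Consider two signals, each with its own traversal with $s$ repeats. Let $\xi(t),\xi'(t)$ be the signs visited at step $t$, and let $\kappa(t)$ be the similarity of the states whose waves are being visited. Then
\[
\Bigl|\sum_t\xi(t)\Bigr|\le s\qquad\text{and}\qquad
\Bigl|\sum_t\xi(t)\xi'(t)\Bigr|\le\sum_t\kappa(t)+2s+\frac{8T}{k}.
\]
\end{lemma}

\begin{proof}
The first bound holds because the signs at the fresh steps sum to zero. For the second bound we distinguish three kinds of steps. In each case we will set aside some steps that are not fresh for one of the two traversals. Altogether these contribute at most $2s$.

\emph{The current symbols differ.} Call the signal with the longer runs slow, and the other one fast. Partition these steps into maximal intervals in which the slow signal stays in one run and the fast signal stays in one cell. Set aside the steps that are not fresh for the fast signal. Within an interval the slow sign is constant, and the remaining steps visit consecutive signs of one cell of the fast signal. So their sum is at most the length of a fast run in absolute value.

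An interval begins when the slow signal enters a run or the fast signal enters a cell. We charge the interval to that run or cell, whose length is at least $k$ times the length of a fast run. Every run and every cell is entered once. The runs and cells of both signals have total length $4T$, so these steps contribute at most $4T/k$.

In the other two cases we set aside the steps that are not fresh for the first signal, and we simply count the remaining steps.

\emph{The symbols agree but the letters differ.} Each signal has $T/(QL_0)$ blocks, so at most $2T/(QL_0)$ pairs of blocks are visited. For a pair with different letters, equal symbols require that the first signal is in a cell $\theta$ at which the two polynomials agree. There are at most $Q/k$ such cells, and so at most $QL_0/k$ such steps. In total these are at most $2T/k$ steps.

\emph{The letters agree.} Partition all steps into at most $2N$ intervals in which both signals stay in the same waves. Consider one interval, with states $Y,Y'$. Equal letters require that $Y$ and $Y'$ have the same letter for the current set $J$ of the first signal. Within the first wave, the indices with this property have density $\kappa(Y,Y')$ and repeat with period $L/k$. The fresh steps in the interval visit consecutive indices. So at most $\kappa(Y,Y')$ times the length of the interval, plus $L/k$, of them have the property. In total these are at most $\sum_t\kappa(t)+2T/k$ steps.
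\end{proof}

\subsection{The makespan gap}

\begin{lemma}\label{lem:yes}
If the circuit is satisfiable, there is a non-preemptive schedule of makespan at most $1.0001\,T$.
\end{lemma}

\begin{proof}
We go through the configurations from Lemma~\ref{lem:align}. For each of them, we process the $L$ levels at the positions $p_c$ in lockstep, taking one level from every track at a time. Such a group of levels needs one time slot if its total width $5k+X$ is at most $m$. Otherwise two slots suffice. Levels at positions that a track skips are processed at the appropriate place in the sequence, one level per slot. They need at most $(k+2)T/k^2$ slots in total.

Fix a configuration of the sequence. All light tracks are linked. So within a channel, a light and the heavy track have similarity $1/2$, and two light tracks have similarity $1/4$. States in different channels have similarity $0$. The coefficients in~\eqref{eq:X} have absolute values summing to $3k$. By Lemma~\ref{lem:inner}, the average of $X^2$ over the $L$ groups is therefore at most
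\[
2\Bigl(k+\frac{k(k-1)}4-2\cdot\frac k2\cdot\frac k2+\frac{k^2}4\Bigr)+\frac{(3k)^2}{k}\le11k .
\]
By~\eqref{eq:k}, a group needs two slots only if $X>k/4000$. By Markov's inequality for $X^2$, this happens for an $O(1/k)$-fraction of the groups. So the makespan is at most $(1+O(1/k))T$, which is at most $1.0001\,T$ for large $m$.
\end{proof}

\begin{lemma}\label{lem:no}
If the circuit is unsatisfiable, every schedule has makespan more than $1.00125\,T$, even if preemption and migration are allowed.
\end{lemma}

\begin{proof}
Suppose that some schedule ends by time $C=T+s$, where $s=\lceil T/800\rceil$. We first extract traversals from it.

For a track $c$, call a level \emph{current} from the completion of the previous level until its own completion. The first level is current from time $0$, and the last level remains current until time $C$. Each level is current during a half-open interval of length at least one, and only jobs of current levels can run.

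Integrate over $[0,C)$ the width of the current level of $c$ minus the number of running jobs of $c$. The integrand is nonnegative, and the integral is at most $s$ times the maximum width of $c$. Since at most $m$ jobs run at any time, the integral of $(5k+X-m)^+$ is at most $8ks$, where $X$ is taken at the current levels. Hence there is a $\zeta\in[0,1)$ such that, writing $X(t)$ for the value at time $\zeta+t-1$,
\begin{equation}\label{eq:over}
\sum_{t=1}^C\bigl(5k+X(t)-m\bigr)^+\le8ks .
\end{equation}
Every level is current at one or more of these $C$ times. So they define a traversal with $s$ repeats for every track, and a nondecreasing sequence of configurations. From now on $a,b,a_i,b_i$ denote the signs visited at a step.

We weight each step by the price $\pi=2-a-b\in[0,4]$. By~\eqref{eq:k} and~\eqref{eq:over},
\begin{equation}\label{eq:upper}
\frac1k\sum_t\pi X\le\frac{4(m-5k)C}{k}+32s\le\frac C{500}+32s .
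\end{equation}
On the other hand, $a^2=b^2=1$ and~\eqref{eq:X} give
\[
\pi X=\sum_{i=1}^k\Bigl(1-aa_i-bb_i\ +\ ab-ab_i-ba_i\ +\ 2a_i+2b_i-a-b\Bigr).
\]
We sum over $t$ and apply Lemma~\ref{lem:stall} to every term. The linear terms lose at most $6s$ for each $i$. Each of the five products loses at most $2s+8T/k$ beyond its similarities. For $ab$, $ab_i$ and $ba_i$ the similarities are zero, as the channels differ. Thus
\[
\frac1k\sum_t\pi X\ge\sum_t\frac1k\sum_{i=1}^k\Bigl(1-\kappa(Y_{i,A},Y_{A,A})-\kappa(Y_{i,B},Y_{B,B})\Bigr)-16s-\frac{40T}k ,
\]
where the states are taken at step $t$.

Each bracket on the right is nonnegative, and it is at least $1/4$ if $i$ is not linked. By Lemma~\ref{lem:few}, there are at most $(N/k)L+s=T/k+s$ steps with $3k/4$ or more linked tracks. At each of the other steps, of which there are at least $T-T/k$, the average bracket is at least $1/16$. Hence
\[
\frac1k\sum_t\pi X\ge\frac T{16}-16s-\frac{41T}k .
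\]
Together with~\eqref{eq:upper} and $s\le T/800+1$, this yields
\[
0.0625\,T\le48s+\frac C{500}+\frac{41T}k\le0.0620025\,T+49+\frac{41T}k .
\]
Since $T\ge k$, this is false for large $m$.
\end{proof}

Lemmas~\ref{lem:size}, \ref{lem:yes} and~\ref{lem:no} give our reduction.

\begin{theorem}\label{thm:reduction}
There are absolute constants $m_0,c_0\ge1$ and a deterministic algorithm with the following properties. It receives an integer $m\ge m_0$ and a circuit with $\nu\ge2$ inputs and depth at most $D$, where $D\ge\log_2\nu$. Let $\bar n=2^{61\nu/m+(mD)^{c_0}}$. In time $\bar n^{c_0}$ it outputs an integer $T$ and an instance of $P|prec,p_j=1|C_{\max}$ with $m$ machines and $n$ jobs, $2^{\nu/m}\le n\le\bar n$, that consists of fewer than $m$ tracks. If the circuit is satisfiable, the optimal makespan is at most $1.0001\,T$. Otherwise it is more than $1.00125\,T$, even with preemption.
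\end{theorem}

The lower bounds follow by choosing $m$ appropriately.

\begin{theorem}\label{thm:main}
The following statements hold for $P|prec,p_j=1|C_{\max}$, with or without preemption, and even for disjoint unions of at most $m$ tracks.
\begin{enumerate}
\item[(a)] Assume Hypothesis~A. There is a constant $c>0$ such that, for every sufficiently large fixed $m$, no $1.001$-approximation algorithm for $m$ machines runs in time $O(n^{cm})$. Moreover, for no unbounded nondecreasing function $\mu$ is there a polynomial time $1.001$-approximation algorithm for the instances with $m\le\mu(n)$.
\item[(b)] Assume Hypothesis~B. For no constants $\beta\ge1$ and $\eps\in(0,1)$ is there a $1.001$-approximation algorithm with running time $O(2^{m^\beta}n^{m^{1-\eps}})$. Moreover, there is no polynomial time $1.001$-approximation algorithm for the instances with $m\le(\log n)^{\eps}$.
\end{enumerate}
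\end{theorem}

\begin{proof}
We have $1.001\cdot1.0001<1.00125$. So a $1.001$-approximation for the instance from Theorem~\ref{thm:reduction} decides whether the circuit is satisfiable.

(a) Let $\delta$ be as in Hypothesis~A, put $c=\delta/62$, and fix any $m\ge\max\{m_0,62c_0/\delta\}$. Apply the reduction to circuits of depth at most $\nu^{1/(2c_0)}$. For large $\nu$ we have $\bar n\le2^{62\nu/m}$. Both the reduction and an algorithm with running time $O(n^{cm})$ then take time $O(2^{\delta\nu})$, contradicting the hypothesis.

For the second statement, suppose that the algorithm runs in time $O(n^{c'})$, and choose $m$ as above with $cm\ge c'$. Since $n\ge2^{\nu/m}$, the constructed instances satisfy $m\le\mu(n)$ for large $\nu$. We get the same contradiction.

(b) After removing duplicate clauses, a 3-CNF on $\nu$ variables is a circuit of depth $D=O(\log\nu)$. Choose $m=\lceil\nu^\gamma\rceil$ with $\gamma=\eps/(2(\beta+c_0+1))$. Then $(mD)^{c_0}=O(\sqrt\nu)$ and $\gamma<1/2$, so $\log\bar n=O(\nu/m)$. Also $m^\beta=O(\sqrt\nu)$. The reduction followed by an algorithm of the first kind thus takes time
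\[
2^{O(\sqrt\nu+\nu/m^{\eps})}=2^{O(\nu^{1-\eps\gamma})},
\]
which contradicts Hypothesis~B.

Finally, $\log n\ge\nu/m=\Omega(\nu^{1-\gamma})$ and $\gamma<\eps(1-\gamma)$. So $m\le(\log n)^\eps$ for large $\nu$. A polynomial time algorithm for such instances would decide 3SAT in time $2^{O(\nu^{1-\gamma})}$, again a contradiction.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AW} S.~Aaronson and A.~Wigderson. Algebrization: a new barrier in complexity theory. \emph{ACM Trans. Comput. Theory} 1(1), 2009.

\bibitem{AHWW} A.~Abboud, T.~D. Hansen, V.~Vassilevska Williams, and R.~Williams. Simulating branching programs with edit distance and friends. \emph{STOC}, 2016.

\bibitem{ARW} A.~Abboud, A.~Rubinstein, and R.~Williams. Distributed PCP theorems for hardness of approximation in P. \emph{FOCS}, 2017.

\bibitem{Ligero} S.~Ames, C.~Hazay, Y.~Ishai, and M.~Venkitasubramaniam. Ligero: lightweight sublinear arguments without a trusted setup. \emph{CCS}, 2017.

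\bibitem{BGW} M.~Ben-Or, S.~Goldwasser, and A.~Wigderson. Completeness theorems for non-cryptographic fault-tolerant distributed computation. \emph{STOC}, 1988.

\bibitem{BF} H.~L. Bodlaender and M.~R. Fellows. W[2]-hardness of precedence constrained $K$-processor scheduling. \emph{Oper. Res. Lett.} 18, 1995.

\bibitem{BGH} B.~Bukh, V.~Guruswami, and J.~H{\aa}stad. An improved bound on the fraction of correctable deletions. \emph{IEEE Trans. Inf. Theory} 63, 2017.

\bibitem{CCH} R.~Canetti, Y.~Chen, J.~Holmgren, A.~Lombardi, G.~N. Rothblum, R.~D. Rothblum, and D.~Wichs. Fiat--Shamir: from practice to theory. \emph{STOC}, 2019.

\bibitem{CGLRR} L.~Chen, S.~Goldwasser, K.~Lyu, G.~N. Rothblum, and A.~Rubinstein. Fine-grained complexity meets IP = PSPACE. \emph{SODA}, 2019.

\bibitem{DW} S.~Das and A.~Wiese. A simpler QPTAS for scheduling jobs with precedence constraints. \emph{ESA}, 2022. arXiv:2501.09091.

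\bibitem{DolevW} D.~Dolev and M.~K. Warmuth. Profile scheduling of opposing forests and level orders. \emph{SIAM J. Algebraic Discrete Methods} 6, 1985.

\bibitem{FS} U.~Feige and C.~Scheideler. Improved bounds for acyclic job shop scheduling. \emph{Combinatorica} 22, 2002.

\bibitem{Garg} S.~Garg. Quasi-PTAS for scheduling with precedences using LP hierarchies. \emph{ICALP}, 2018.

\bibitem{GKR} S.~Goldwasser, Y.~T. Kalai, and G.~N. Rothblum. Delegating computation: interactive proofs for muggles. \emph{J. ACM} 62, 2015.

\bibitem{Graham} R.~L. Graham. Bounds for certain multiprocessing anomalies. \emph{Bell System Tech. J.} 45, 1966.

\bibitem{IM} P.~Indyk and R.~Motwani. Approximate nearest neighbors: towards removing the curse of dimensionality. \emph{STOC}, 1998.

\bibitem{Jansen} K.~Jansen. Precedence constraint scheduling on a fixed number of machines. arXiv:2611.09392, 2026.

\bibitem{KLM} Karthik C.~S., B.~Laekhanukit, and P.~Manurangsi. On the parameterized complexity of approximating dominating set. \emph{J. ACM} 66, 2019.

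\bibitem{LRK} J.~K. Lenstra and A.~H.~G. Rinnooy Kan. Complexity of scheduling under precedence constraints. \emph{Oper. Res.} 26, 1978.

\bibitem{LR} E.~Levey and T.~Rothvoss. A $(1+\eps)$-approximation for makespan scheduling with precedence constraints using LP hierarchies. \emph{STOC}, 2016.

\bibitem{Li} S.~Li. Towards PTAS for precedence constrained scheduling via combinatorial algorithms. \emph{SODA}, 2021.

\bibitem{LFKN} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM} 39, 1992.

\bibitem{MS} M.~Mastrolilli and O.~Svensson. Hardness of approximating flow and job shop scheduling problems. \emph{J. ACM} 58, 2011.

\bibitem{MIT} MIT Hardness Group, J.~Brunner, E.~D. Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li, and J.~Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

\bibitem{OpenAI} OpenAI. A polynomial-time algorithm for three-machine unit-job scheduling. Preprint, \url{github.com/openai/math}, September 2026.

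\bibitem{SH} R.~E. Stearns and H.~B. Hunt III. Power indices and easier hard problems. \emph{Math. Systems Theory} 23, 1990.

\bibitem{Svensson} O.~Svensson. Hardness of precedence constrained scheduling on identical machines. \emph{SIAM J. Comput.} 40, 2011.

\end{thebibliography}

\end{document}
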